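\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ot}{\tilde O}
\newcommand{\spl}{\operatorname{split}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\calP}{\mathcal P}

\title{Directed Single-Source Maximum Flow\\ up to Any Subpolynomial Bound in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The input to the \emph{$k$-bounded single-source maximum flow} problem is a directed $n$-vertex $m$-edge graph with integer capacities and a source $s$. For every vertex $v$, the task is to report the maximum flow value from $s$ to $v$, or that this value is at least $k$. On acyclic graphs, network coding solves the problem in $m\poly(k)$ time [Cheung, Lau and Leung FOCS'11]. On general sparse graphs, the best exact bound for arbitrary $k$ comes from one flow computation per vertex. A recent algorithm [Haeupler, Jiang and Saranurak 2026] runs in $k^{\omega}m^{1+o(1)}$ time, but it only gives an $n^{o(1)}$-approximation.

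We give an exact randomized algorithm for general directed graphs that takes $m^{1+\delta+o(1)}k^{O(1/\delta)}$ time for every $\delta>0$. This is almost-linear for all $k=m^{o(1)}$. Under the Orthogonal Vectors Conjecture, almost-linear time is impossible for $k=m^{\Omega(1)}$. For larger $k$, we improve the approximation factor attainable in $k^{\omega}m^{1+o(1)}$ time from $n^{o(1)}$ to $1+o(1)$.

Both results follow from a structural theorem. Every capacitated directed graph has a mimicking network of size $m^{1+o(1)}$ and cycle rank $m^{o(1)}$ that preserves the maximum flow between every two vertex sets within a factor of $1+o(1)$.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic question about a network is how much flow a given source can send to each of the other vertices. Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges and positive integer capacities, and let $\lambda_G(s,v)$ be the maximum flow value from $s$ to $v$. In undirected graphs, all of these values can be computed in almost-linear time \cite{ALPS23}. In directed graphs, they conditionally require quadratic time when they are large \cite{AVY18,KT18}. This leads to the \emph{$k$-bounded single-source maximum flow} problem: given $s$ and $k$, compute
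\[
\lambda^k_G(s,v):=\min\{k,\lambda_G(s,v)\}\qquad\text{for all } v\ne s .
\]
In 2011, Cheung, Lau and Leung \cite{CLL13} solved this problem on directed acyclic graphs (DAGs) in $m\poly(k)$ time. They push random vectors through the graph in topological order and read off each answer as a rank.

When the graph has cycles, these vectors are defined by a sparse linear system over a finite field, and no comparably fast way to solve it is known. For arbitrary $k$, the exact bounds in the literature are $nm^{1+o(1)}$, by one flow computation per vertex \cite{CKL22}, and, for unit capacities, the all-pairs bounds $O(m^\omega)$ \cite{CLL13} and $\ot((kn)^\omega)$ \cite{AJ23}. Here $\omega$ is the matrix multiplication exponent. Better bounds for $k\le4$ follow from algorithms for edge-connected components, after adding an edge of capacity $k$ from every vertex to $s$. They are linear for $k\le3$ \cite{GIK24} and $\ot(m\sqrt n)$ for $k=4$ \cite{GKKPP26}. Recently, Haeupler, Jiang and Saranurak \cite{HJS26} pointed to this gap between DAGs and general graphs and gave an $n^{o(1)}$-approximation in $k^\omega m^{1+o(1)}$ time.

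We show that the exact problem can be solved in almost-linear time for every subpolynomial $k$. Throughout, $k$ and the capacities are at most $\poly(m)$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a directed graph $G$ with integer capacities, a source $s$ and a bound $k$, with high probability computes $\lambda^k_G(s,v)$ for all $v\ne s$ in $m^{1+o(1)}2^{O(\sqrt{\log m\log k})}$ time.
\end{theorem}

By the inequality of arithmetic and geometric means, this running time is at most $m^{1+\delta+o(1)}k^{O(1/\delta)}$ for every $\delta>0$. Theorem~\ref{thm:main} follows from the case $\varepsilon=1/(2k)$ of the next result. For $\varepsilon=1/\log m$, that result replaces the factor $n^{o(1)}$ of \cite{HJS26} by $1+o(1)$ within the same time bound.

\begin{theorem}\label{thm:approx}
For every $\varepsilon\in(0,1]$, one can compute with high probability numbers $a_v$ such that $\lambda^k_G(s,v)\le a_v\le(1+\varepsilon)\lambda^k_G(s,v)$ for all $v\ne s$, in $k^\omega m^{1+o(1)}2^{O(\sqrt{\log m\log(1/\varepsilon)})}$ time.
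\end{theorem}

The range $k=m^{o(1)}$ is conditionally the whole range in which the exact problem admits almost-linear time. This is a routine adaptation of the reduction in \cite{AVY18}.

\begin{proposition}\label{prop:lower}
Let $\gamma,\eta\in(0,1)$ be constants. Under the Orthogonal Vectors Conjecture, no algorithm solves all instances with $k\le m^\gamma$ exactly in $m^{1+o(1)}k^{1-\eta}$ time.
\end{proposition}

In the same range, we also obtain almost-linear time algorithms for single-source vertex connectivity and for directed Steiner edge and vertex connectivity (Corollary~\ref{cor:apps}).

\paragraph{Related Works.}
The global minimum cut of a directed graph is better understood. Gabow \cite{Gab95} computes it in $\ot(mk)$ time when capacities are one and its value is at most $k$. Fleischmann, Li, Saranurak and Wang \cite{FLSW26} recently obtained almost-linear time for all values. These algorithms find one smallest cut. They do not determine the flow values of the vertices that lie behind larger cuts.

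\subsection{Our Approach}

Our approach resembles the framework that Saranurak and Yingchareonthawornchai \cite{SY22} developed for undirected vertex connectivity. That framework alternates two steps. The first breaks the graph into expanders, in which all small cuts are unbalanced, at the price of a small set of terminals. The second replaces the graph by a mimicking network for the terminals. Our construction also has two steps, and the second differs substantially.

\paragraph{Expanders or Terminals.}
Given a set $T$ of terminal edges, we find a new terminal set $T'$ of at most half the capacity. Within each strongly connected component of $G-T'$, the old terminals are expanding: a cheap cut leaves almost all of them on one side. After $O(\log m)$ rounds no terminals remain, and we have an \emph{expander hierarchy}. This step is known in substance. Such hierarchies go back to P\u{a}tra\c{s}cu and Thorup \cite{PT07}, and directed versions appear in \cite{BBST24,BBLST25,FLL25}.

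\paragraph{Mimicking Networks with Few Cycles.}
The mimicking networks of \cite{SY22} have size $|T|2^{O(k^2)}$, and their algorithm makes progress by shrinking the graph. This is not available to us. The factor $2^{O(k^2)}$ is too large, and in a directed graph even reachability among $|T|$ terminals can carry $\Omega(|T|^2)$ bits.

We instead let the network grow and make progress on its cycles. We take many copies of the graph, arranged in a ring, and let each expanding edge lead from one copy to the next. The edges that close the ring are routed through a common \emph{hub}. They are only a small fraction of all copies, so by expansion the hub hardly changes the value of any cut. The remaining cycles can be broken by repeatedly deleting a few hubs from each strongly connected component. On such a graph, block Gaussian elimination solves the linear system of \cite{CLL13} quickly.

\subsection{New Mimicking Networks}

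The construction does not depend on $k$ and preserves flows of all values. Recall that the \emph{cycle rank} of a directed graph is the least number of rounds needed to make it acyclic, when each round deletes one vertex from every strongly connected component. Theorem~\ref{thm:network}, with capacities rescaled, gives the following.

\begin{theorem}\label{thm:overview}
Let $G$ be a capacitated directed graph and let $\varepsilon=m^{-o(1)}$. In $m^{1+o(1)}$ time, one can construct with high probability a graph $H$ of size $m^{1+o(1)}$ and cycle rank $m^{o(1)}$ that contains $m^{o(1)}$ copies of each vertex of $G$ and has the following property. For all disjoint $A,B\subseteq V$, the maximum flow in $H$ from the copies of $A$ to the copies of $B$ lies between $\lambda_G(A,B)$ and $(1+\varepsilon)\lambda_G(A,B)$.
\end{theorem}

The closest earlier result is the congestion-preserving \emph{DAG projection} of \cite{HJS26}, which is also assembled from copies of $G$. It is fully acyclic, but it loses a factor of $n^{o(1)}$. By allowing a small cycle rank, we reduce the loss so far that rounding recovers exact values.

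Several ingredients are borrowed. Adding a star on an expanding edge set is the shortcut technique of \cite{BBLST25}. Unrolling a cyclic network in time is classical in network coding \cite{ACLY00}. Eliminating separators last is the idea of nested dissection \cite{LRT79}, which \cite{CLL13} applied to planar graphs. Our contribution is to close the unrolled network through the stars, so that no flow is lost, and to let all expanders of similar size share one ring, so that the number of copies stays subpolynomial.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the results that we use. Section~\ref{sec:alg} derives Theorems~\ref{thm:main}, \ref{thm:approx} and~\ref{thm:overview} from two tools. The first tool, the mimicking network, is constructed in Section~\ref{sec:network} from the hierarchy of Section~\ref{sec:eot}. The second, network coding on graphs with few cycles, is in Section~\ref{sec:coding}. Section~\ref{sec:open} lists open problems. Proposition~\ref{prop:lower} and Corollary~\ref{cor:apps} are proved in Appendix~\ref{sec:omitted}.

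\section{Preliminaries}\label{sec:prelim}

Graphs are directed and have no loops. Parallel edges are allowed. Each edge $e$ has a positive integer capacity $c(e)$, and $c(X)$ is the total capacity of an edge set $X$. We assume that the input graph has no isolated vertices, so $n\le2m$. We abbreviate ``strongly connected component'' to SCC. ``With high probability'' means with probability at least $1-m^{-C}$ for any prescribed constant $C$, and $\ot$ hides factors polylogarithmic in $m$. We let $\omega<2.372$ be a constant such that $K\times K$ matrices can be multiplied and inverted, and their rank computed, with $O(K^\omega)$ field operations.

For $Z\subseteq V$, let $\partial Z$ be the set of edges \emph{entering} $Z$, and let $\rho(Z)=c(\partial Z)$. For disjoint $A,B\subseteq V$, the maximum flow value from $A$ to $B$ is
\[
\lambda_G(A,B)=\min\{\rho(Z): B\subseteq Z\subseteq V-A\},
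\]
and we put $\lambda^k_G(A,B)=\min\{k,\lambda_G(A,B)\}$. We measure how evenly $Z$ divides an edge set $X$ by
\[
\spl_Z(X)=\min\bigl\{\,c(\{(u,v)\in X: v\in Z\}),\ c(\{(u,v)\in X: v\notin Z\})\,\bigr\}.
\]
If $X_1,\dots,X_r$ are disjoint subsets of $X$, then
\begin{equation}\label{eq:super}
\textstyle\sum_i\spl_Z(X_i)\le\spl_Z(X).
\end{equation}

Besides the Schwartz--Zippel lemma, we use the following three results. They are needed only in Section~\ref{sec:eot}.

\begin{theorem}[\cite{CKL22,ST83}]\label{thm:maxflow}
In a graph of size $M$ with integer capacities at most $\poly(m)$, an integral maximum flow and a minimum cut can be computed with high probability in $\ot(M^{1+o(1)})$ time. Within this time, one can also list the endpoints and values of the paths in a path decomposition of the flow.
\end{theorem}

\begin{theorem}[Directed cut-matching game \cite{KRV09,Lou10}]\label{thm:game}
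There are a constant $\alpha\in(0,1]$, a number $R=\log^{O(1)}m$ and a randomized strategy for the following game on an even number $N\le3m$ of tokens. In each of $R$ rounds, the strategy takes $\ot(N)$ time to divide the tokens into halves $S$ and $\bar S$. It then receives an arbitrary perfect matching directed from $S$ to $\bar S$, and another one directed from $\bar S$ to $S$. With high probability, in the union of all the matchings, every set of $a\le N/2$ tokens has at least $\alpha a$ entering edges and at least $\alpha a$ leaving edges.
\end{theorem}

The original game has $O(\log^2N)$ rounds. We play it $O(\log m)$ times, so that the failure probability is small in terms of $m$ even when $N$ is small. The union of the matchings is Eulerian, so the two conclusions are equivalent.

\begin{theorem}[Directed expander decomposition \cite{SP25,FLL25}]\label{thm:decomp}
Let $J$ be an uncapacitated directed multigraph of size $M\le\poly(m)$ with at least $m$ vertices, and let $\psi\in(0,1)$. In $\ot(M/\psi)$ time, one can find with high probability a set $F$ of $\ot(\psi M)$ edges with the following property. For every SCC $\Gamma$ of $J-F$ and every $S\subseteq\Gamma$, at least $\psi\min\{|S|,|\Gamma-S|\}$ edges of $J$ lead from $\Gamma-S$ to $S$.
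\end{theorem}

The cited papers bound conductance, which implies the inequality stated here.

\section{The Single-Source Algorithm}\label{sec:alg}

This section proves the main theorems, assuming two tools that are established later. We begin with a special case that shows why the method gives exact answers.

\paragraph{Warm up.}
Suppose that $G$ has an edge set $X$ such that $G-X$ is acyclic and $\spl_Z(X)\le q\rho(Z)$ for all $Z$. Take $D$ copies of $G-X$, numbered $0,\dots,D-1$, and one hub vertex. For each $(u,v)\in X$ and each $i<D-1$, connect $u$ in copy $i$ to $v$ in copy $i+1$. Also connect $u$ in copy $D-1$ to the hub, and the hub to $v$ in copy $0$. All of these edges get the capacity of $(u,v)$.

Any flow in $G$ can be repeated in all copies, which multiplies its value by $D$. Conversely, repeat a cut $Z$ in all copies and put the hub on the cheaper side. The resulting cut costs at most $(D+q+1)\rho(Z)$. So if $D>(q+1)k$, dividing by $D$ and rounding down recovers every flow value up to $k$. Every cycle of the new graph passes through the hub.

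\paragraph{General Graphs.}
A general graph has $\Theta(\log m)$ nested levels of expanding edge sets. Applying the warm-up construction at every level would create $D^{\Theta(\log m)}$ copies. We apply it only $L=o(\log m)$ times and, in exchange, allow many hubs in one component. The next two definitions describe the outcome.

\begin{definition}\label{def:layering}
An \emph{$(L,g)$-layering} of a graph $H$ assigns a layer in $\{0,\dots,L\}$ to each vertex. Writing $H_{\le j}$ for the subgraph induced by layers $0,\dots,j$, we require that
\begin{enumerate}
\item $H_{\le0}$ is acyclic, and
\item for each $j\ge1$, every SCC of $H_{\le j}$ has at most $g$ vertices of layer $j$.
\end{enumerate}
\end{definition}

A graph with an $(L,g)$-layering has cycle rank at most $Lg$.

\begin{definition}\label{def:network}
A graph $H$ is an \emph{$\varepsilon$-mimicking network of width $W$} for $G$ if $V(H)\supseteq V\times\Omega$ for a set $\Omega$ of size $W$, and all disjoint $A,B\subseteq V$ satisfy
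\[
W\lambda_G(A,B)\ \le\ \lambda_H(A\times\Omega,B\times\Omega)\ \le\ (1+\varepsilon)W\lambda_G(A,B).
\]
\end{definition}

Our first tool is proved in Section~\ref{sec:network}.

\begin{theorem}\label{thm:network}
There is an algorithm $\textsc{Unroll}(G,\varepsilon,L)$ that, given $\varepsilon\in(0,1]$ and an integer $L\ge1$, with high probability outputs an $\varepsilon$-mimicking network $H$ for $G$ such that
\begin{enumerate}
\item $H$ has width $W=(\varepsilon^{-1}\log m)^{O(L)}$,
\item $H$ has integer capacities and $O(Wm)$ vertices and edges, and
\item $H$ comes with an $(L,g)$-layering, where $g=O(n^{1/L}\log m)$.
\end{enumerate}
It takes $m^{1+o(1)}+O(LWm)$ time.
\end{theorem}

The second tool is proved in Section~\ref{sec:coding}. It is essential that its running time contains $g^2$ rather than $g^L$.

\begin{theorem}\label{thm:coding}
Let $H$ be a graph with integer capacities, $M$ vertices and edges in total, and a given $(L,g)$-layering with $g\ge1$. Let $s\in V(H)$, let $K\ge1$ be an integer, and let $p$ be a prime. There is an algorithm $\textsc{Encode}(H,s,K)$ that uses $O(2^Lg^2K^\omega M)$ operations in $\mathbb F_p$ and outputs a $K\times K$ matrix $Y_v$ for each vertex $v$. For every fixed $B\subseteq V(H)-\{s\}$, with probability at least $1-2(L+K)KM/p$,
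\[
\rank\,[Y_v]_{v\in B}=\lambda^K_H(s,B),
\]
where $[Y_v]_{v\in B}$ denotes the matrices placed side by side.
\end{theorem}

Algorithm~\ref{alg:main} combines the two tools. We may assume that $\varepsilon\ge1/(2k)$, since this value will already give exact answers.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{A graph $G=(V,E)$, a source $s$, a bound $k$, and $\varepsilon\in[1/(2k),1]$}
\KwOut{A $(1+\varepsilon)$-approximation $a_v$ of $\lambda^k_G(s,v)$ for each $v\ne s$}
$b\gets\log(\varepsilon^{-1}\log m)$ and $L\gets\lceil\sqrt{(\log m)/b}\,\rceil$\;
$H\gets\textsc{Unroll}(G,\varepsilon,L)$; let $W=|\Omega|$ be its width and let $K\gets kW$\;
Form $H^*$ from $H$ by adding a vertex $v^*$ of layer $0$ for each $v\in V$\;
For all $\tau\in\Omega$ and $v\ne s$, add edges $s^*\to(s,\tau)$ and $(v,\tau)\to v^*$ of capacity $K$\;
$(Y_x)_{x\in V(H^*)}\gets\textsc{Encode}(H^*,s^*,K)$\;
\Return{$a_v=\rank(Y_{v^*})/W$ for each $v\ne s$}
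\caption{\textsc{SingleSource}$(G,s,k,\varepsilon)$}\label{alg:main}
\end{algorithm}

\paragraph{Correctness.}
The added vertices lie on no cycle, so $H^*$ has an $(L,g)$-layering. Fix $B\subseteq V-\{s\}$ and let $B^*=\{v^*:v\in B\}$. A cut of capacity less than $K$ contains no added edge. Hence, by Theorem~\ref{thm:coding} with a sufficiently large prime, with high probability
\[
\rank\,[Y_x]_{x\in B^*}=\lambda^K_{H^*}(s^*,B^*)=\min\{kW,\ \lambda_H(\{s\}\times\Omega,B\times\Omega)\}.
\]
Definition~\ref{def:network} now gives
\begin{equation}\label{eq:answer}
\lambda^k_G(s,B)\ \le\ \frac1W\rank\,[Y_x]_{x\in B^*}\ \le\ (1+\varepsilon)\lambda^k_G(s,B).
\end{equation}
A union bound over the singletons $B$ proves the guarantee of Theorem~\ref{thm:approx}. When $\varepsilon=1/(2k)$, the additive error in \eqref{eq:answer} is at most $1/2$, so $\lfloor a_v\rfloor=\lambda^k_G(s,v)$.

\paragraph{Running Time.}
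Since $k\le\poly(m)$, we have $b=O(\log m)$. Both $Lb$ and $(\log n)/L$ are therefore $O(\sqrt{b\log m})$. It follows that each of $2^L$, $g$ and $W$ is at most
\begin{equation}\label{eq:overhead}
2^{O(\sqrt{b\log m})}=m^{o(1)}\,2^{O(\sqrt{\log m\log(1/\varepsilon)})}.
\end{equation}
In particular, a prime $p=\poly(m)$ suffices, and a field operation takes $\ot(1)$ time. The graph $H^*$ has size $O(Wm)$. So the total time, including the final rank computations, is
\[
m^{1+o(1)}+\ot\bigl(2^Lg^2(kW)^\omega Wm\bigr)=k^\omega m^{1+o(1)}2^{O(\sqrt{\log m\log(1/\varepsilon)})}.
\]
This proves Theorem~\ref{thm:approx}. Theorem~\ref{thm:main} follows by taking $\varepsilon=1/(2k)$, because $\log k=O(\sqrt{\log m\log k})$. For Theorem~\ref{thm:overview}, take the same $H$ and divide its capacities by $W$. When $\varepsilon=m^{-o(1)}$, the bound \eqref{eq:overhead} is $m^{o(1)}$, and hence so are $W$ and $Lg$.

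\paragraph{Consequences.}
Let $\kappa_G(x,y)$ be the least number of vertices, other than $x$ and $y$, whose removal destroys all paths from $x$ to $y$. It is infinite if $(x,y)$ is an edge.

\begin{corollary}\label{cor:apps}
Let $G$ be a directed graph and let $k=m^{o(1)}$. Each of the following can be done with high probability in $m^{1+o(1)}$ time.
\begin{enumerate}
\item Given $s$, assign labels of $m^{o(1)}$ bits to the vertices, so that for any fixed $B\subseteq V-\{s\}$ the value $\lambda^k_G(s,B)$ can be computed from the labels of $B$ in $|B|m^{o(1)}$ time.
\item Given $s$, compute $\min\{k,\kappa_G(s,v)\}$ for all $v\ne s$.
\item Given $U\subseteq V$, find an edge cut attaining $\min_{x\ne y\in U}\lambda_G(x,y)$, or report that this minimum is at least $k$. The same holds for vertex cuts and $\kappa_G$.
\end{enumerate}
\end{corollary}

\section{Expanders or Terminals in Directed Graphs}\label{sec:eot}

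Here we compute the hierarchy on which the mimicking network is built. Closely related statements are proved in \cite{BBLST25,FLL25}. We derive the exact form that we need from the results in Section~\ref{sec:prelim}, using the standard device of fake edges \cite{BPS20}.

\begin{definition}\label{def:hierarchy}
A \emph{hierarchy of height $h$} assigns a level in $\{1,\dots,h\}$ to each edge of $G$. Let $G_i$ be the graph on $V$ formed by the edges of level at most $i$. For an SCC $C$ of $G_i$, let $X(i,C)$ be the set of edges of level exactly $i$ with both ends in $C$. If this set is nonempty, we call $(i,C)$ a \emph{cluster} and $X(i,C)$ its \emph{core}. The hierarchy has \emph{quality $q$} if
\[
\sum_{\text{clusters }(i,C)}\spl_Z(X(i,C))\le q\,\rho(Z)\qquad\text{for all }Z\subseteq V .
\]
\end{definition}

Distinct clusters have disjoint cores, and some edges may belong to no core.

\begin{theorem}\label{thm:hierarchy}
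A hierarchy of height $O(\log m)$ and quality $\log^{O(1)}m$ can be computed with high probability in $m^{1+o(1)}$ time.
\end{theorem}

The theorem follows by repeating the next lemma.

\begin{lemma}[Expanders or Terminals]\label{lem:eot}
Given a nonempty set $T\subseteq E$, one can compute with high probability, in $m^{1+o(1)}$ time, a partition $\calP$ of $V$ and a set $T'\subseteq E$ such that
\begin{enumerate}
\item $c(T')\le c(T)/2$,
\item every SCC of $G-T'$ lies within one part of $\calP$, and
\item $\sum_{P\in\calP}\spl_Z(T_P)\le q_0\,\rho(Z)$ for all $Z\subseteq V$,
\end{enumerate}
where $T_P$ is the set of edges of $T-T'$ with head in $P$, and $q_0=\log^{O(1)}m$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
Let $T_1=E$. While $T_i\ne\emptyset$, apply Lemma~\ref{lem:eot} to $T_i$ and let $T_{i+1}$ be the new terminal set. Capacities are positive integers, so this ends after $h=O(\log m)$ rounds. The level of an edge $e$ is the largest $i$ with $e\in T_i$.

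Fix $i$. The graph $G_i$ is a subgraph of $G-T_{i+1}$, so each of its SCCs lies within one part $P$ of the partition from round $i$. Edges of level $i$ belong to $T_i-T_{i+1}$. Thus the cores of level $i$ are disjoint, and each is contained in one of the sets $T_P$ of that round. By \eqref{eq:super} and the third property, they contribute at most $q_0\rho(Z)$ in total. The quality is therefore $hq_0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:eot}}

Let $\alpha$ and $R$ be as in Theorem~\ref{thm:game}, and set
\[
w=\frac{c(T)}m,\qquad\eta=\frac{\alpha}{112R},\qquad\Delta=\Bigl\lceil\frac{\ln(3m)}{\eta}\Bigr\rceil,\qquad\beta=10\Delta,\qquad\hat c(e)=\Bigl\lfloor\frac{\beta c(e)}w\Bigr\rfloor .
\]
Each $e\in T$ places $2\lceil c(e)/(2w)\rceil$ tokens at its head. This number lies between $c(e)/w$ and $c(e)/w+2$. So there are between $m$ and $3m$ tokens, and every vertex holds an even number of them.

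\paragraph{Algorithm.}
Start with $T'=\emptyset$ and the single piece $V$. To process a piece $P$ that holds $N_P$ tokens, play the game of Theorem~\ref{thm:game} on these tokens. When a matching from one half $S$ to the other half $\bar S$ is needed, compute a maximum flow in $G[P]$ with capacities $\hat c$. In this flow problem, each token of $S$ can supply one unit and each token of $\bar S$ can absorb one unit. There are two cases.
\begin{itemize}
\item The flow has value at least $(1/2-\eta)N_P$. Its paths define a partial matching, whose edges we call \emph{real}. Complete it to a perfect matching with at most $\eta N_P$ arbitrary \emph{fake} edges, and continue the game.
\item The flow has smaller value. Let $P'\subseteq P$ be the sink side of a minimum cut. Add all edges from $P-P'$ to $P'$ to $T'$, abandon the game, and process the pieces $P'$ and $P-P'$.
\end{itemize}
The pieces whose game is completed form the partition $\calP$.

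Let $J$ be the graph on all tokens that consists of the real edges of the completed games. It has at most $3Rm$ edges. Apply Theorem~\ref{thm:decomp} to $J$, with $\psi=1/\log^{O(1)}m$ small enough that $|F|\le R\eta m$. For each $P\in\calP$, let $\Gamma_P$ be a largest SCC of $J-F$ among the tokens of $P$, and \emph{discard} the other tokens of $P$. Finally, add to $T'$ every edge of $T$ at least half of whose tokens were discarded.

\paragraph{Running Time.}
Consider a split of $P$. The capacity of the minimum cut is the sum of three terms: the number of tokens of $S$ in $P'$, the number of tokens of $\bar S$ in $P-P'$, and the $\hat c$-capacity of the edges from $P-P'$ to $P'$. This sum is less than $(1/2-\eta)N_P$. Hence each side holds more than $\eta N_P$ tokens, and the recursion has depth at most $\Delta$. Pieces at the same depth are disjoint, and each piece needs at most $2R$ flow computations. By Theorems~\ref{thm:maxflow}--\ref{thm:decomp}, the total time is $m^{1+o(1)}$.

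\paragraph{Size.}
A split of $P$ adds edges of $\hat c$-capacity at most $N_P/2$. All splits together thus add $\hat c$-capacity at most $3m\Delta/2$. Since $c(e)\le(w/\beta)(\hat c(e)+1)$, the true capacity of these edges is at most
\[
\frac w\beta\Bigl(\frac{3m\Delta}2+m\Bigr)\le\frac{c(T)}4 .
\]

For $P\in\calP$, let $f_P$ count the edges of its game that are fake or belong to $F$. Then $\sum_Pf_P\le6R\eta m+R\eta m=7R\eta m$. Order the SCCs of $J-F$ on the tokens of $P$ topologically, and consider the SCC that contains a median token. The tokens in earlier SCCs number at most $N_P/2$, and every edge of the game that enters this set is counted by $f_P$. By Theorem~\ref{thm:game}, there are at most $f_P/\alpha$ such tokens. Considering leaving edges gives the same bound for the tokens in later SCCs.

So at most $2f_P/\alpha$ tokens of $P$ are discarded, and at most $14R\eta m/\alpha=m/8$ tokens in all. An edge added in the last step has capacity at most $2w$ times its number of discarded tokens. These edges therefore have total capacity at most $c(T)/4$. This proves the first property.

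\paragraph{Correctness.}
Each split removes all edges in one direction between its two sides. By induction on the recursion, every SCC of $G-T'$ stays within one piece. This is the second property.

For the third, fix $Z\subseteq V$ and $P\in\calP$, and let $S$ be the set of tokens of $\Gamma_P$ that are located in $Z$. Every $e\in T_P$ has at least $c(e)/(2w)$ tokens in $\Gamma_P$, so
\[
\spl_Z(T_P)\le2w\min\{|S|,|\Gamma_P-S|\}.
\]
At least $\psi\min\{|S|,|\Gamma_P-S|\}$ real edges lead from $\Gamma_P-S$ to $S$. Each of them corresponds to a unit flow path in $G[P]$ that uses an edge of $\partial Z$. Over the $2R$ flows of the game, an edge $e$ carries at most $2R\hat c(e)\le2R\beta c(e)/w$ such paths. Hence
\[
\spl_Z(T_P)\le\frac{4R\beta}{\psi}\,c\bigl(\partial Z\cap E(G[P])\bigr).
\]
The graphs $G[P]$ are disjoint, so summing over $P$ proves the third property with $q_0=4R\beta/\psi$. \qed

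\section{Almost Acyclic Mimicking Networks}\label{sec:network}

We now prove Theorem~\ref{thm:network}. Compute a hierarchy of height $h=O(\log m)$ and quality $q=\log^{O(1)}m$ by Theorem~\ref{thm:hierarchy}, and set
\[
t=\lceil n^{1/L}\rceil,\qquad D=\lceil(q+1)/\varepsilon\rceil,\qquad\Omega=\{0,\dots,D-1\}^L,\qquad W=D^L .
\]

\subsection{Grouping Clusters by Size}

Every cluster $(i,C)$ has $2\le|C|\le t^L$. Its \emph{class} is the unique $j\in\{1,\dots,L\}$ with $t^{j-1}<|C|\le t^j$. The edges of its core also have class $j$. An edge that belongs to no core has class $0$. Let $G^{(j)}$ be the graph on $V$ formed by the edges of class at most $j$.

\begin{lemma}\label{lem:classes}
The following hold for every $j\in\{0,\dots,L\}$.
\begin{enumerate}
\item If $(i,C)$ is a cluster of class at most $j$, then $C$ lies within one SCC of $G^{(j)}$.
\item Every SCC of $G^{(j)}$ has at most $t^j$ vertices.
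\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, it suffices to show that every edge $e$ of the strongly connected graph $G_i[C]$ has class at most $j$. Suppose that $e$ belongs to a core $X(i',C')$. Then $i'\le i$, so $C'$ is strongly connected in $G_i$. Since $C'$ meets $C$, we have $C'\subseteq C$. Hence $|C'|\le t^j$.

For the second statement, let $S$ be an SCC of $G^{(j)}$ with at least two vertices. Let $e$ be an edge of maximum level in $G^{(j)}[S]$, and let $i$ be its level. Then $S$ is strongly connected in $G_i$, so $S\subseteq C$ for an SCC $C$ of $G_i$. We have $e\in X(i,C)$, and $e$ has class at most $j$. Therefore $|S|\le|C|\le t^j$.
\end{proof}

\subsection{The Construction}

For $\tau\in\Omega$ and $j\ge1$, let $\tau^{+j}$ be obtained from $\tau$ by adding one to coordinate $j$, modulo $D$. Let $\tau^{+0}=\tau$, and write $\tau_{>j}=(\tau_{j+1},\dots,\tau_L)$.

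\begin{definition}\label{def:H}
The graph $H$ has two kinds of vertices.
\begin{itemize}
\item For each $v\in V$ and $\tau\in\Omega$, there is a \emph{copy} $(v,\tau)$, of layer $0$.
\item For each core $X$ of class $j$ and each tuple $\sigma=(\sigma_{j+1},\dots,\sigma_L)$ with entries in $\{0,\dots,D-1\}$, there is a \emph{hub} $(X,\sigma)$, of layer $j$.
\end{itemize}
For each edge $e=(u,v)$ of $G$, of class $j$, and each $\tau\in\Omega$, the graph $H$ contains one \emph{lift} of $e$ from $(u,\tau)$ to $(v,\tau^{+j})$.
\begin{itemize}
\item If $j=0$ or $\tau_j<D-1$, the lift is \emph{direct}. It is the single edge $(u,\tau)\to(v,\tau^{+j})$.
\item If $j\ge1$ and $\tau_j=D-1$, the lift is \emph{wrapped}. It is the path
\[
(u,\tau)\to(X,\tau_{>j})\to(v,\tau^{+j}),
\]
where $X$ is the core that contains $e$.
\end{itemize}
Distinct lifts use distinct edges, and every edge of a lift of $e$ has capacity $c(e)$.
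\end{definition}

The graph $H$ has $O(Wm)$ vertices and edges and can be written down in $O(LWm)$ time. Also $W=(\varepsilon^{-1}\log m)^{O(L)}$. The next two lemmas complete the proof of Theorem~\ref{thm:network}.

\subsection{Flows and Cuts}

\begin{lemma}\label{lem:mimic}
$H$ is an $\varepsilon$-mimicking network for $G$.
\end{lemma}

\begin{proof}
Fix disjoint $A,B\subseteq V$. Let $f$ be a maximum flow from $A$ to $B$ in $G$, and send $f(e)$ units along every lift of every edge $e$. Each map $\tau\mapsto\tau^{+j}$ is a permutation of $\Omega$. So exactly one lift of $e=(u,v)$ starts at each copy of $u$, and exactly one ends at each copy of $v$. The net flow out of $(v,\tau)$ thus equals the net flow out of $v$. Flow is conserved at the hubs because every lift is a path. This proves $\lambda_H(A\times\Omega,B\times\Omega)\ge W\lambda_G(A,B)$.

For the other inequality, choose $Z$ with $B\subseteq Z\subseteq V-A$ and $\rho(Z)=\lambda_G(A,B)$. We define a set $\hat Z\subseteq V(H)$ whose copies are exactly $Z\times\Omega$. A direct lift of $e$ enters $\hat Z$ only if $e\in\partial Z$, so the direct lifts contribute at most $W\rho(Z)$ to the cut.

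It remains to place the hubs. Fix a core $X$. Let $x_1$ be the capacity of its edges with head in $Z$, and let $x_0=c(X)-x_1$. Each edge of $X$ has exactly $W/D$ wrapped lifts.
\begin{itemize}
\item If $x_1\le x_0$, put all hubs of $X$ outside $\hat Z$. A wrapped lift of $(u,v)\in X$ can enter $\hat Z$ only by its second edge, and it does so only if $v\in Z$. These lifts contribute at most $(W/D)x_1$.
\item If $x_0<x_1$, put all hubs of $X$ inside $\hat Z$. A wrapped lift of $(u,v)\in X$ can enter $\hat Z$ only by its first edge, and it does so only if $u\notin Z$. In that case, either $v\notin Z$ or $(u,v)\in\partial Z$. These lifts contribute at most $(W/D)(x_0+c(X\cap\partial Z))$.
\end{itemize}
In both cases the contribution is at most $(W/D)(\spl_Z(X)+c(X\cap\partial Z))$. The cores are disjoint and the hierarchy has quality $q$. So the capacity entering $\hat Z$ is at most
\[
W\rho(Z)+\frac WD(q+1)\rho(Z)\le(1+\varepsilon)W\lambda_G(A,B).\qedhere
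\]
\end{proof}

\subsection{Cycles}

\begin{lemma}\label{lem:layers}
The layers in Definition~\ref{def:H} form an $(L,th)$-layering of $H$.
\end{lemma}

\begin{proof}
Fix $j\in\{0,\dots,L\}$. Let $\hat S$ be an SCC of $H_{\le j}$ with at least two vertices, and take a closed walk in $H_{\le j}$ that visits all of $\hat S$. Every vertex of $H_{\le j}$, whether a copy or a hub, has coordinates $j+1,\dots,L$.

\begin{claim}\label{claim:constant}
Coordinates $j+1,\dots,L$ are constant along the walk, and the walk uses no edge from a lift of class greater than $j$.
\end{claim}

\begin{proof}
Fix $r>j$. The hubs of layer $r$ are absent from $H_{\le j}$, so the only lifts of class $r$ available to the walk are direct. Each of them increases coordinate $r$ by one, as an integer. All other edges of $H_{\le j}$ leave coordinate $r$ unchanged. This is clear for direct lifts of other classes. It also holds for an edge at a hub, because the hub has some layer $j'\le j$ and records all coordinates beyond $j'$. Thus coordinate $r$ never decreases. Since the walk is closed, it never increases either.
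\end{proof}

Hubs are adjacent only to copies. Consider two successive copies $(u,\tau)$ and $(v,\tau')$ on the walk. If they are joined by a direct lift, then $(u,v)$ is an edge of $G^{(j)}$ by Claim~\ref{claim:constant}. Otherwise a hub lies between them. Then $u$ and $v$ both belong to the cluster of that hub, which has class at most $j$, and so $u$ reaches $v$ in $G^{(j)}$ by Lemma~\ref{lem:classes}(1). It follows that all copies in $\hat S$ are copies of vertices of a single SCC $S$ of $G^{(j)}$. By Lemma~\ref{lem:classes}(2), $|S|\le t^j$.

If $j=0$, then $|S|=1$ and the walk consists of direct lifts of loops. As $G$ has no loops, $H_{\le0}$ is acyclic.

Now let $j\ge1$. A hub of layer $j$ in $\hat S$ belongs to a cluster $(i,C)$ of class $j$ such that $C$ meets $S$. By Lemma~\ref{lem:classes}(1), $C\subseteq S$. Clusters of the same level $i$ are vertex-disjoint, and each cluster of class $j$ has more than $t^{j-1}$ vertices. So at most $t$ clusters of each level occur, and at most $th$ in all. By Claim~\ref{claim:constant}, each of them has only one hub in $\hat S$.
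\end{proof}

\section{Network Coding on Layered Graphs}\label{sec:coding}

It remains to prove Theorem~\ref{thm:coding}. The algebraic description of flow values below is classical \cite{Mas72,CLL13}, and a formulation with one $K\times K$ block per vertex pair appears in \cite{AJ23}. We include its short proof and then show how to evaluate it using the layering.

\subsection{Flow Values as Ranks}

Reduce every capacity above $K$ to $K$, which does not change $\lambda^K_H$. For each edge $e$, let $F_e$ be a $K\times c(e)$ matrix and let $F'_e$ be a $c(e)\times K$ matrix, with distinct indeterminates as entries. Let $\Lambda$ be the block matrix, indexed by pairs of vertices of $H$, with the $K\times K$ blocks
\[
\Lambda_{uv}=\sum_{e\text{ from }u\text{ to }v}F_eF'_e .
\]
For a vertex set $S$, let $\Lambda_S$ be the principal submatrix on the blocks of $S$. The polynomial $\det(I-\Lambda_S)$ has constant term one and degree at most $2K|S|$. In particular, it is nonzero. Define $Y_v$ to be the block $(s,v)$ of $(I-\Lambda)^{-1}$, and write $Y_S=[Y_v]_{v\in S}$.

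\begin{lemma}\label{lem:rank}
For every $B\subseteq V(H)-\{s\}$, the rank of $Y_B$ over the field of rational functions with coefficients in $\mathbb F_p$ is $\lambda^K_H(s,B)$.
\end{lemma}

\begin{proof}
The rank is at most $K$, the number of rows. Let $B\subseteq Z\subseteq V(H)-\{s\}$ and let $\bar Z=V(H)-Z$. The block row $Y_{V(H)}(I-\Lambda)$ is zero outside block $s$. Restricting it to the columns of $Z$ gives
\[
Y_Z\,(I-\Lambda_Z)=Y_{\bar Z}\,\Lambda_{\bar Z,Z}.
\]
The matrix $\Lambda_{\bar Z,Z}$ is a sum of one term of rank at most $c(e)$ for each $e\in\partial Z$, and $I-\Lambda_Z$ is invertible. Hence $\rank Y_B\le\rank Y_Z\le\rho(Z)$. This proves the upper bound.

For the lower bound, let $r=\lambda^K_H(s,B)$. There are simple paths $\pi_1,\dots,\pi_r$ from $s$ to $B$ that together use each edge $e$ at most $c(e)$ times. Give the paths through $e$ distinct indices in $\{1,\dots,c(e)\}$. If $\pi_i$ has index $\ell$ on $e$, set $F_e[i,\ell]=F'_e[\ell,i]=1$. Set all other indeterminates to zero.

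Under this assignment, $\Lambda$ is the adjacency matrix of $r$ disjoint paths on the index set $V(H)\times\{1,\dots,K\}$, where the $i$th path follows $\pi_i$ with second coordinate $i$. So $\Lambda$ is nilpotent and $(I-\Lambda)^{-1}=\sum_{d\ge0}\Lambda^d$. Let $v_i\in B$ be the end of $\pi_i$. The submatrix of $Y_B$ with rows $1,\dots,r$ and columns $(v_1,1),\dots,(v_r,r)$ is then the identity matrix. Its determinant is therefore a nonzero rational function.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coding}}

\paragraph{Algorithm.}
Substitute independent uniformly random elements of $\mathbb F_p$ for the indeterminates. For a vertex set $S$, to \emph{solve on $S$} means to compute $x=y(I-\Lambda_S)^{-1}$ for a given $K\times K|S|$ matrix $y$. One solve on $V(H)$, with $y$ equal to the identity in block $s$ and zero elsewhere, gives all the matrices $Y_v$.

We describe how to solve on a set $S\subseteq V(H_{\le j})$ by recursion on $j$, starting from $S=V(H)$ and $j=L$. Process the SCCs $C$ of $H[S]$ in topological order. The part of $x$ on $C$ is determined by
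\[
x_C\,(I-\Lambda_C)=y',\qquad\text{where }\ y'=y_C+\sum_{u\in S\text{ in an earlier SCC}}x_u\Lambda_{u,C}.
\]
If $j=0$, then $C$ is a single vertex and $x_C=y'$.

If $j\ge1$, let $U$ be the set of vertices of layer $j$ in $C$, and let $S'=C-U$. The set $C$ lies within an SCC of $H_{\le j}$, so $|U|\le g$. Also $S'\subseteq V(H_{\le j-1})$. Using index $1$ for $S'$ and index $2$ for $U$, write
\[
I-\Lambda_C=\begin{pmatrix}\Phi_{11}&\Phi_{12}\\ \Phi_{21}&\Phi_{22}\end{pmatrix},\qquad\Sigma_C=\Phi_{22}-\Phi_{21}\Phi_{11}^{-1}\Phi_{12}.
\]
Then $x_C=(x_1,x_2)$ is given by
\begin{equation}\label{eq:schur}
x_2=\bigl(y'_2-y'_1\Phi_{11}^{-1}\Phi_{12}\bigr)\Sigma_C^{-1},\qquad x_1=\bigl(y'_1-x_2\Phi_{21}\bigr)\Phi_{11}^{-1}.
\end{equation}
Since $\Phi_{11}=I-\Lambda_{S'}$, this needs two recursive solves on $S'$. The sets in the recursion do not depend on $y$. We therefore compute each $\Sigma_C^{-1}$ once in advance, in order of increasing $j$. To form $\Sigma_C$, we perform one solve on $S'$ for each of the $|U|$ block rows of $\Phi_{21}$. If some $\Sigma_C$ is singular, the algorithm fails.

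\paragraph{Correctness.}
Fix $B$ and let $r=\lambda^K_H(s,B)$. For each $j\in\{1,\dots,L\}$, the sets $C$ that occur at stage $j$ of the recursion are disjoint. So the product of all the polynomials $\det(I-\Lambda_C)$ is nonzero and has degree at most $2LKM$. By Lemma~\ref{lem:rank}, the polynomial matrix $\det(I-\Lambda)\,Y_B$ has a nonzero $r\times r$ minor, and this minor has degree at most $2K^2M$. By the Schwartz--Zippel lemma, with probability at least $1-2(L+K)KM/p$, neither polynomial vanishes at the chosen point. Assume this event.

For each set $S$ in the recursion, $\det(I-\Lambda_S)$ is the product of $\det(I-\Lambda_C)$ over the SCCs $C$ of $H[S]$, so it is nonzero. Hence $\det\Sigma_C=\det(I-\Lambda_C)/\det(I-\Lambda_{S'})$ is nonzero as well, and the algorithm computes the matrices $Y_v$ correctly. The chosen minor shows that $\rank Y_B\ge r$. All larger minors vanish identically by Lemma~\ref{lem:rank}, so $\rank Y_B=r$.

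\paragraph{Running Time.}
We count in units of $O(K^\omega)$ field operations. Let $\|S\|$ be the number of vertices and edges of $H[S]$. Computing the nonzero blocks of $\Lambda$ costs $O(M)$.

In a solve on $S$, all the products with $\Lambda_{u,C}$, $\Phi_{12}$ and $\Phi_{21}$ together cost $O(\|S\|)$. The product with $\Sigma_C^{-1}$ costs $O(|U|^2)=O(g|C|)$. By \eqref{eq:schur}, a solve at stage $j$ therefore costs at most $a_j\|S\|$, where $a_0=O(1)$ and $a_j=2a_{j-1}+O(g)$. This gives $a_j=O(2^jg)$.

At stage $j$, forming $\Sigma_C$ costs $O(ga_{j-1}\|C\|)$, and inverting it costs $O(|U|^3)=O(g^2|C|)$. Summing over the disjoint sets $C$ of each stage, and then over the stages, gives $O(2^Lg^2M)$ units. This also covers the final solve. \qed

\section{Open Problems}\label{sec:open}

\paragraph{Dependence on $k$.}
For $k=m^\gamma$, our exact algorithm takes $m^{1+O(\sqrt\gamma)+o(1)}$ time, whereas $m^{1+O(\gamma)}$ suffices on DAGs. We do not obtain an exact algorithm with running time $m^{1+o(1)}\poly(k)$. It would follow from $\varepsilon$-mimicking networks of size $m^{1+o(1)}\poly(1/\varepsilon)$ with layerings as good as ours, if they can be built in time almost linear in their size.

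\paragraph{Witnesses and Derandomization.}
Our algorithm reports values. A flow or a cut for one chosen target costs one further maximum flow computation. Can minimum cuts for all targets $v$ with $\lambda_G(s,v)<k$ be listed in almost-linear time for every $k=m^{o(1)}$? We also do not know a deterministic almost-linear time algorithm for this range, even on DAGs.

\paragraph{Mimicking Networks.}
The graph in Theorem~\ref{thm:overview} still has cycles, so it is not a DAG projection in the sense of \cite{HJS26}. Does every directed graph have a DAG of size $m^{1+o(1)}$ that preserves all maximum flow values within a constant factor?

\appendix

\section{Omitted Proofs}\label{sec:omitted}

\subsection{Proof of Proposition~\ref{prop:lower}}

In the Orthogonal Vectors problem, we are given two sets $\mathcal X,\mathcal Y\subseteq\{0,1\}^d$ of size $N$ and must decide whether some $x\in\mathcal X$ and $y\in\mathcal Y$ have inner product zero. The conjecture states that no randomized algorithm does this in $N^{2-\Omega(1)}\poly(d)$ time. It follows from the randomized Strong Exponential Time Hypothesis \cite{Wil05}.

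Let $k=\lfloor N^\gamma\rfloor$, and divide $\mathcal X$ into $\lceil N/k\rceil$ blocks of size at most $k$. Create a source $s$. For each block, create separate vertices for the vectors $x$ in the block, for the $d$ coordinates, and for all $y\in\mathcal Y$. Add an edge of capacity one from $s$ to each $x$. Within each block, add an edge of capacity $k$ from $x$ to coordinate $i$ if $x_i=1$, and from coordinate $i$ to $y$ if $y_i=1$.

The maximum flow from $s$ to the vertex $y$ of a block is the number of vectors in that block that are not orthogonal to $y$. Indeed, only these vectors reach $y$, each receives at most one unit from $s$, and the other capacities are large enough to carry all of these units. So an orthogonal pair exists exactly when one of the $k$-bounded flow values is smaller than the size of its block.

The number of edges satisfies $N\le m=O(N^2d/k)$, so $k\le m^\gamma$. An algorithm with running time $m^{1+o(1)}k^{1-\eta}$ would solve the instance in $N^{2-\gamma\eta+o(1)}\poly(d)$ time. \qed

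\subsection{Proof of Corollary~\ref{cor:apps}}

For the first item, run Algorithm~\ref{alg:main} with $\varepsilon=1/(2k)$, and label $v$ with $Y_{v^*}$, $W$ and $p$. By \eqref{eq:overhead}, $K=m^{o(1)}$. By \eqref{eq:answer}, a query is answered by computing the rank of a $K\times K|B|$ matrix, dividing by $W$ and rounding down.

For the second item, replace each vertex $v$ by an edge $v^-\to v^+$ of capacity one, and each edge $(u,v)$ by an edge $u^+\to v^-$ of capacity $k$. The $k$-bounded flow value from $s^+$ to $v^-$ is $\min\{k,\kappa_G(s,v)\}$, so Theorem~\ref{thm:main} applies.

For the third item, choose any $\min\{k,|U|\}$ vertices of $U$ as roots. Consider an optimal edge or vertex cut of value less than $k$, which separates $x\in U$ from $y\in U$. Some root $r$ is not removed by this cut: either there are $k$ roots, or $x$ itself is a root. After the removal, $x$ does not reach $r$, or $r$ does not reach $y$. So the optimum is attained by a pair that contains a root. Run the single-source algorithm from every root, both in $G$ and in its reverse, and take the best pair within $U$. One maximum flow computation for this pair gives the cut. There are at most $2k=m^{o(1)}$ single-source computations. \qed

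\end{document}
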